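# Beyond the Hoffman bound: cliques in generalized Paley graphs have size $o(\sqrt p)$ for almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega(q,d)$ be the largest size of a subset of $\mathbb F_q$ in which all differences are $d$-th powers. For fixed $d$, Hoffman-type bounds, the Lovász theta function and the polynomial method all give upper bounds of order $\sqrt q$. We prove that $\omega(p,d)=o(\sqrt p)$ for almost all primes $p$, simultaneously for all $d\ge4$. This follows from a theorem valid in every finite field: a clique of size comparable to $\sqrt q$ forces certain Jacobi sums to be asymptotically real.

## 1. Introduction

Let $d\ge2$ divide $q-1$, and let $\Gamma_d\le\mathbb F_q^\times$ be the subgroup of index $d$. Put
$$\omega(q,d)=\max\{|A| : A\subseteq\mathbb F_q,\ A-A\subseteq\Gamma_d\cup\{0\}\}.$$
If $-1\notin\Gamma_d$, this equals $1$. Otherwise it is the clique number of the generalized Paley graph $G=\mathrm{Cay}(\mathbb F_q,\Gamma_d)$, that is, the stability number of $\overline G$.

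These graphs are a basic test case for spectral bounds. Benedetto Proença, de Carli Silva and Coutinho [BCC] showed that Hoffman's bounds for the stability and chromatic numbers are dual, and that the best bound in their family of weighted Hoffman bounds is the theta function of Lovász [Lo]. The nontrivial eigenvalues of $G$ have modulus at most $\sqrt q$, so
$$\vartheta(\overline G)\ge 1-\frac{\lambda_{\max}(G)}{\lambda_{\min}(G)}\ge\frac{\sqrt q}{d}.$$
Thus, for fixed $d$, no bound in that family goes below order $\sqrt q$. For primes $p$, the Paley graph conjecture predicts $\omega(p,d)=p^{o(1)}$. The difficulty of going below order $\sqrt p$ is known as the square-root barrier.

### Previous results

* The classical bound is $\omega(q,d)\le\sqrt q$. The subfield $\mathbb F_{\sqrt q}$ attains it when $q$ is a square and $d\mid\sqrt q+1$ [BDR]. For odd $q$, Yip [Y1] proved that this is the only case of equality, by showing that exact equality constrains the arguments of Gauss sums.
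* Hanson and Petridis [HP] used Stepanov's method to prove, for primes $p$,
$$\omega(p,d)\le\sqrt{p/d}+1. \tag{1}$$
Di Benedetto, Solymosi and White [DSW] gave another proof.
* Yip [Y2] proved $\omega(q,d)\le\sqrt{q/d}+\sqrt{q/p}$ when $q$ is an odd power of $p$.
* Kalmynin [Ka] and Cochrane, Yip and Yoo [CYY] have refined the Hanson–Petridis method by studying its extremal and near-extremal cases.

To my knowledge, all previous upper bounds for fixed $d$ have order $\sqrt q$.

### New results

**Theorem 1.** *For every $\varepsilon>0$, all but $o(x/\log x)$ of the primes $p\le x$ satisfy*
$$\omega(p,d)<\varepsilon\sqrt p\qquad\text{for every divisor } d\ge4 \text{ of } p-1 .$$

Since $\overline G$ is vertex-transitive, its fractional chromatic number is $p/\omega(p,d)$. So, for fixed $d\ge4$ and almost all $p$ for which $G$ is defined, both dual Hoffman bounds for $\overline G$ miss the truth by an unbounded factor, for every choice of generalized adjacency matrix.

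In fixed characteristic, the barrier can be broken for almost all extension degrees exactly when the subfield construction never applies.

**Theorem 2.** *Let $p$ be an odd prime, let $d\ge4$ be coprime to $p$, and let $q>1$ be the least power of $p$ with $q\equiv1\pmod d$. Suppose that $-1$ is not a power of $p$ modulo $d$. Then for every $\varepsilon>0$, the set of $k$ with $\omega(q^k,d)\ge\varepsilon q^{k/2}$ has density zero.*

The hypothesis is necessary. If $-1$ is a power of $p$ modulo $d$, then $d\mid q^{k/2}+1$ for every odd $k$, and so $\omega(q^k,d)=q^{k/2}$.

Both theorems come from a criterion that holds in all finite fields and tolerates a small proportion of missing edges. Multiplicative characters are extended by $\chi(0)=0$, and
$$J(\alpha,\beta)=\sum_{s\in\mathbb F_q}\alpha(s)\beta(1-s)$$
is the Jacobi sum. It has modulus $\sqrt q$ when $\alpha$, $\beta$ and $\alpha\beta$ are nontrivial. Call $(\alpha,\beta)$ *admissible* if $\alpha$, $\beta$, $\alpha\beta$ and $\alpha\bar\beta$ are all nontrivial.

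**Theorem 3.** *For every $\varepsilon>0$ there are $\eta>0$ and $q_0$ with the following property. Let $q\ge q_0$, let $(\alpha,\beta)$ be an admissible pair of characters of $\mathbb F_q^\times$, and let $A\subseteq\mathbb F_q$ have size at least $\varepsilon\sqrt q$. If $\alpha(x-y)=\beta(x-y)=1$ for at least $(1-\eta)|A|^2$ pairs $(x,y)\in A^2$, then*
$$|\operatorname{Im}J(\alpha,\beta)|\le\varepsilon\sqrt q .$$

If $\chi$ has order $d\ge4$, then $(\chi,\chi^2)$ is admissible. For example, write a prime $p\equiv1\pmod 8$ as $a^2+b^2$ with $b$ even. A quartic character has $J(\chi,\chi^2)=\pm a\pm bi$ [BEW, §3.2]. Hence $\omega(p,4)=o(\sqrt p)$ along every sequence of such primes for which $|b|/\sqrt p$ is bounded away from zero.

**What is not proved.** For $d=2$ (the ordinary Paley graph) and $d=3$ there is no admissible pair of characters trivial on $\Gamma_d$, and these cases remain open. The argument does not remove the exceptional primes in Theorem 1, and it gives no explicit rate of decay.

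### Method

Give each point of $\mathbb F_q$ mass $q^{-1/2}$, so that a clique of size comparable to $\sqrt q$ has mass comparable to $1$. As $q\to\infty$, we construct limits $k_\chi$ of the matrices $\chi(x-y)$, in the spirit of graph limit theory [ES]. The limit keeps the structured part of these matrices and discards the random-like part.

Three characters with trivial product satisfy a star–triangle relation whose constant is a Jacobi sum. Orthogonality of the rows can be lost in the limit, but the star–triangle relation survives. The reason is that a sum of triple products is carried by the few points where all three factors are large.

We then evaluate one matrix coefficient in two ways, using the pairs $(\alpha,\beta)$ and $(\alpha,\bar\beta)$. The clique makes this coefficient nonzero, and the two normalized Jacobi sums must agree.

Star–triangle relations are familiar from statistical mechanics and from Jones's spin models [Jo]. The intertwining identity (9) below is a variant of the eigenvector property underlying Nomura's algebra [No].

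## 2. Character sums

Let $\nu_q$ be $q^{-1/2}$ times counting measure on $\mathbb F_q$. In this section all norms and integrals refer to $\nu_q$. For a nontrivial character $\chi$, define
$$U_\chi f(x)=\int\chi(x-y)f(y)\,d\nu_q(y).$$

**Lemma 4.** *For every function $f$ and every $S\subseteq\mathbb F_q$,*
$$\|U_\chi f\|_\infty\le\|f\|_1,\qquad \|U_\chi f\|_2\le\|f\|_2,\qquad \|U_\chi1_S\|_4^4\le3\nu_q(S)^4+3\nu_q(S)^2q^{-1/2}.$$

*Proof.* The first bound is immediate. The additive characters diagonalize $U_\chi$, and its eigenvalues are $0$ and Gauss sums divided by $\sqrt q$. This gives the second bound.

For the third, expand
$$\|U_\chi1_S\|_4^4=q^{-5/2}\sum_{x_1,\dots,x_4\in S}\ \sum_{t\in\mathbb F_q}\chi(t-x_1)\chi(t-x_2)\bar\chi(t-x_3)\bar\chi(t-x_4).$$
Let $m$ be the order of $\chi$. Weil's bound [LN, Theorem 5.41] states that $|\sum_t\chi(F(t))|\le(r-1)\sqrt q$ if $F$ is monic, is not an $m$-th power, and has $r$ distinct roots. Apply it to
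$$F(t)=(t-x_1)(t-x_2)(t-x_3)^{m-1}(t-x_4)^{m-1}.$$
If some value occurs exactly once among the $x_i$, the inner sum has modulus at most $3\sqrt q$. There are at most $3|S|^2$ other quadruples, and for them the inner sum has modulus at most $q$. ∎

A character $\chi$ is *even* if $\chi(-1)=1$.

**Lemma 5 (star–triangle relation).** *Let $\lambda,\mu,\rho$ be nontrivial even characters with $\lambda\mu\rho=1$. For all $x,y,z\in\mathbb F_q$,*
$$\sum_{t}\lambda(t-x)\mu(t-y)\rho(t-z)=J(\lambda,\mu)\,\bar\lambda(y-z)\bar\mu(x-z)\bar\rho(x-y)-1+q\,1_{x=y=z}. \tag{2}$$

*Proof.* If all three points coincide, both sides equal $q-1$. If exactly two coincide, both sides equal $-1$.

Suppose the points are distinct. The term $t=z$ vanishes. For $t\ne z$ the summand is $\lambda\big(\frac{t-x}{t-z}\big)\mu\big(\frac{t-y}{t-z}\big)$. Substitute
$$s=\frac{(t-x)(y-z)}{(t-z)(y-x)},\qquad 1-s=\frac{(t-y)(z-x)}{(t-z)(y-x)}.$$
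The summand becomes
$$\lambda(s)\mu(1-s)\,\bar\lambda(y-z)\bar\mu(x-z)\bar\rho(x-y).$$
The variable $s$ takes every value in $\mathbb F_q$ except $(y-z)/(y-x)$, and the missing term equals $1$. ∎

By the symmetry of (2), the constant $J(\lambda,\mu)$ is unchanged when the triple $(\lambda,\mu,\rho)$ is permuted. Integrating (2) over sets $R,S,T$ of measure at most $M$ gives
$$\begin{aligned}
&\int (U_\lambda1_R)(U_\mu1_S)(U_\rho1_T)\,d\nu_q\\
&\qquad=\frac{J(\lambda,\mu)}{\sqrt q}\iiint_{R\times S\times T}\bar\lambda(y-z)\bar\mu(x-z)\bar\rho(x-y)\,d\nu_q^3(x,y,z)+O_M(q^{-1/2}).
\end{aligned}\tag{3}$$
Indeed, the error is exactly $q^{-1/2}\big(\nu_q(R\cap S\cap T)-\nu_q(R)\nu_q(S)\nu_q(T)\big)$.

## 3. The limit at scale $\sqrt q$

Throughout Sections 3 and 4, we assume the following.

> **Setting.** We have prime powers $q_n\to\infty$, admissible pairs $(\alpha_n,\beta_n)$, and sets $A_n\subseteq\mathbb F_{q_n}$ with $|A_n|\ge\varepsilon\sqrt{q_n}$. The proportion of pairs $(x,y)\in A_n^2$ with $\alpha_n(x-y)=\beta_n(x-y)=1$ exceeds $3/4$ and tends to $1$.

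Write $\nu_n=\nu_{q_n}$. Some pair $(x,y)$ and its reverse both have the stated property, so $\alpha_n$ and $\beta_n$ are even. By Lemma 4,
$$\tfrac12\nu_n(A_n)^2\le\operatorname{Re}\langle U_{\alpha_n}1_{A_n},1_{A_n}\rangle\le\nu_n(A_n).$$
Hence $\varepsilon\le\nu_n(A_n)\le2$.

We drop the index $n$ from characters. Let $\mathcal X$ consist of $\alpha,\beta,\alpha\beta,\alpha\bar\beta$ and their conjugates. A triple $(\lambda,\mu,\rho)\in\mathcal X^3$ is *balanced* if $\lambda\mu\rho=1$.

Fix a nonprincipal ultrafilter on $\mathbb N$. All limits in $n$ are taken along it, so every bounded sequence has a limit. For a balanced triple, put
$$\theta(\lambda,\mu)=\lim_n\frac{J(\lambda,\mu)}{\sqrt{q_n}}.$$
This number has modulus $1$. It is invariant under permuting the triple, and it is conjugated when the triple is conjugated.

**Proposition 6.** *There are a $\sigma$-finite measure space $(\Omega,\nu)$, a set $A\subseteq\Omega$ with $0<\nu(A)<\infty$, and symmetric measurable kernels $k_\chi$ on $\Omega^2$ for $\chi\in\mathcal X$, with $|k_\chi|\le1$ and $k_{\bar\chi}=\overline{k_\chi}$, such that:*

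1. *The operator $K_\chi f(x)=\int k_\chi(x,y)f(y)\,d\nu(y)$, defined on $L^1\cap L^2$, extends to a contraction on $L^2(\nu)$.*

2. *Each $k_\chi$ equals $1$ almost everywhere on $A\times A$.*

3. *For each balanced triple, $k_\lambda k_\rho=\overline{k_\mu}$ almost everywhere on $\{|k_\lambda|=1\}$.*

4. *For almost every $a\in A$ there are real functions $u_1,u_2,\ldots\in L^2(\nu)$, supported in $A$, such that for every $\chi\in\mathcal X$,*
$$|K_\chi u_m|\le1,\qquad K_\chi u_m\to k_\chi(a,\cdot)\ \text{ a.e.},\qquad \int|k_\chi(a,y)|^4\,d\nu(y)\le3.$$

5. *For almost every $a\in\Omega$, if $D_\chi$ denotes multiplication by $k_\chi(a,\cdot)$, then every balanced triple satisfies*
$$K_\lambda D_\mu K_\rho=\theta(\lambda,\mu)\,D_{\bar\rho}K_{\bar\mu}D_{\bar\lambda}. \tag{4}$$

*Proof.*

**Step 1: a countable ring of sets.** A *small set* is a sequence $S=(S_n)$ with $S_n\subseteq\mathbb F_{q_n}$ and $\sup_n\nu_n(S_n)<\infty$. Small sets form a Boolean ring under termwise operations, and $A=(A_n)$ is small.

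Given a subring $\mathcal R$, a *step function* is a finite linear combination $g=\sum_i c_i1_{S^i}$ with $S^i\in\mathcal R$. Its $n$-th term is $g_n=\sum_ic_i1_{S^i_n}$. Step functions of several variables are defined in the same way, using products of members of $\mathcal R$. For a kernel $h$ and a set $Z$ in any measure space, put
$$\|h\|_{\square,Z}=\sup_{|f|,|g|\le1}\Big|\iint_{Z\times Z}h(x,y)f(x)g(y)\Big|.$$

We choose a countable subring $\mathcal R$ containing $A$ such that the following hold for all $S\in\mathcal R$, $\chi\in\mathcal X$ and integers $m\ge1$.

* **(R1)** Some step function $g$ satisfies $|g_n|\le|U_\chi1_{S_n}|$ and $|g_n-U_\chi1_{S_n}|\le1/m$ pointwise, for all $n$.
* **(R2)** Some step function $h$ of two variables satisfies $|h_n|\le1$ and $\lim_n\|\chi(x-y)-h_n\|_{\square,S_n}\le1/m$.

Each single requirement can be met by adjoining finitely many small sets.

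For (R1), round the real and imaginary parts of $U_\chi1_{S_n}$ toward zero to multiples of $1/(2m)$. By Lemma 4, the rounded values lie in a finite set independent of $n$. By Chebyshev's inequality, the rounded function is supported on a set of measure at most $4m^2\nu_n(S_n)$. So its nonzero level sets are small.

For (R2), use the weak regularity lemma of Frieze and Kannan [FK]. It states that for a matrix on $V\times V$ with entries of modulus at most $1$, there is a partition of $V$ into at most $C(\delta)$ parts such that replacing the matrix by its block averages changes every bilinear form with $|f|,|g|\le1$ by at most $\delta|V|^2$. Apply this with $V=S_n$ and $\delta$ small enough, allowing empty parts so that their number is independent of $n$. Adjoin the parts, and let the coefficients of $h$ be the limits of the block averages.

Start with the ring generated by $A$. Meet all its countably many requirements, pass to the ring generated, and repeat. The union of these rings is the desired $\mathcal R$.

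**Step 2: the measure space.** By Stone's representation theorem, we may identify $\mathcal R$ with the ring of compact open subsets of a locally compact space $\Omega$, which they cover. The function $\nu(S)=\lim_n\nu_n(S_n)$ is finitely additive on $\mathcal R$. By compactness it is countably additive there. It therefore extends to a $\sigma$-finite measure on the $\sigma$-algebra generated by $\mathcal R$.

Step functions are dense in $L^s$ for $1\le s<\infty$. In any number of variables they satisfy $\int g=\lim_n\int g_n$.

Enumerate $\mathcal R$. For $Z\in\mathcal R$, let $\mathcal P_m(Z)$ be the partition of $Z$ generated by the first $m$ members of $\mathcal R$. By martingale convergence, the averages of a bounded measurable function over the cells of $\mathcal P_m(Z)$ converge to that function almost everywhere on $Z$ and in $L^1(Z)$. The same holds on $Z\times Z$ with the product partitions.

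**Step 3: the kernels and properties 1–4.** The linear functional
$$h\longmapsto\lim_n\iint\chi(x-y)h_n(x,y)\,d\nu_n^2$$
on step functions is bounded in modulus by $\|h\|_{L^1(\nu^2)}$. It is therefore given by integration against a kernel $k_\chi$ with $|k_\chi|\le1$. The characters are even, so we may take $k_\chi$ symmetric, with $k_{\bar\chi}=\overline{k_\chi}$.

By Lemma 4, $|\iint k_\chi(x,y)f(y)g(x)|\le\|f\|_2\|g\|_2$ for step functions $f,g$. Property 1 follows by density.

By the Setting, $\iint_{A\times A}k_\chi=\nu(A)^2$. This gives property 2.

For property 3, take $S,T\in\mathcal R$ of positive measure. Let $\mathbb E\chi$ denote the average of $\chi(x-y)$ over $S_n\times T_n$. Since $\lambda\rho=\bar\mu$, Cauchy–Schwarz gives
$$|\mathbb E\bar\mu-\mathbb E\lambda\,\mathbb E\rho|^2=\big|\mathbb E[(\lambda-\mathbb E\lambda)\rho]\big|^2\le1-|\mathbb E\lambda|^2 .$$
In the limit, the averages of the kernels over $S\times T$ satisfy the same inequality. Martingale convergence yields
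$$|\overline{k_\mu}-k_\lambda k_\rho|^2\le1-|k_\lambda|^2\quad\text{a.e.},$$
which proves property 3.

For property 4, let $S^m$ be the cell of $\mathcal P_m(A)$ containing $a$. For almost every $a$ these cells have positive measure, and we put $u_m=1_{S^m}/\nu(S^m)$. Then $K_\chi u_m(y)$ is the average of $k_\chi(\cdot,y)$ over $S^m$, so its modulus is at most $1$. For each $y$, this average tends to $k_\chi(a,y)$ for almost every $a$. By Fubini's theorem, for almost every $a$ the convergence holds for almost every $y$.

Lemma 4 and Hölder's inequality show that
$$\Big|\int g\,K_\chi1_S\,d\nu\Big|\le3^{1/4}\nu(S)\|g\|_{4/3}$$
for all $S\in\mathcal R$ and all step functions $g$. Thus $\|K_\chi u_m\|_4^4\le3$. Fatou's lemma completes the proof of property 4.

**Step 4: the limit of the left side of (3).** Fix a balanced triple and $R,S,T\in\mathcal R$. Put $Z=R\cup S\cup T$ and $M=\sup_n\nu_n(Z_n)$. We claim that
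$$\lim_n\int(U_\lambda1_{R_n})(U_\mu1_{S_n})(U_\rho1_{T_n})\,d\nu_n=\int(K_\lambda1_R)(K_\mu1_S)(K_\rho1_T)\,d\nu. \tag{5}$$

Let $g^1,g^2,g^3$ be the step functions that (R1) provides for the three factors on the left. Each factor and each $g^i_n$ has $L^2$ norm at most $M^{1/2}$. Replace the factors by the $g^i_n$ one at a time, using
$$\Big|\int f_1f_2f_3\Big|\le\|f_1\|_\infty\|f_2\|_2\|f_3\|_2 .$$
The integral changes by at most $3M/m$.

For every $Y\in\mathcal R$,
$$\Big|\int_Y(K_\lambda1_R-g^1)\,d\nu\Big|=\lim_n\Big|\int_{Y_n}(U_\lambda1_{R_n}-g^1_n)\,d\nu_n\Big|\le\frac{\nu(Y)}m .$$
Hence $|K_\lambda1_R-g^1|\le1/m$ almost everywhere, and likewise for the other two factors. The same replacement therefore changes the right side of (5) by at most $3M/m$.

Since $\int g^1g^2g^3\,d\nu=\lim_n\int g^1_ng^2_ng^3_n\,d\nu_n$, the two sides of (5) differ by at most $6M/m$. Let $m\to\infty$.

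**Step 5: the limit of the right side of (3).** We claim that
$$\begin{aligned}
&\lim_n\iiint_{R_n\times S_n\times T_n}\bar\lambda(y-z)\bar\mu(x-z)\bar\rho(x-y)\,d\nu_n^3\\
&\qquad=\iiint_{R\times S\times T}k_{\bar\lambda}(y,z)k_{\bar\mu}(x,z)k_{\bar\rho}(x,y)\,d\nu^3.
\end{aligned}\tag{6}$$

For $\chi=\bar\lambda,\bar\mu,\bar\rho$, let $h^\chi$ be given by (R2) on $Z$. Then also $\|k_\chi-h^\chi\|_{\square,Z}\le1/m$. For step test functions this follows by taking the limit in $n$. For general test functions it follows by averaging over the partitions of Step 2.

On either side of (6), replace the three kernels by their step approximations one at a time. Once the variable absent from the kernel being replaced is fixed, the rest of the integrand is a product of two one-variable functions bounded by $1$. So each replacement costs at most $M/m$, after taking the limit on the left. After all replacements the two sides agree. Letting $m\to\infty$ proves (6).

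**Step 6: property 5.** Combine (3), (5) and (6), and call the variable in $S$ by the name $a$. The function $(K_\lambda1_R)(K_\rho1_T)$ is integrable, so Fubini's theorem applies. Writing $D_\chi^a$ for multiplication by $k_\chi(a,\cdot)$, we obtain
$$\int_S\langle K_\lambda D^a_\mu K_\rho1_T,1_R\rangle\,d\nu(a)=\theta(\lambda,\mu)\int_S\langle D^a_{\bar\rho}K_{\bar\mu}D^a_{\bar\lambda}1_T,1_R\rangle\,d\nu(a).$$
Both integrands are bounded measurable functions of $a$, and $S\in\mathcal R$ is arbitrary. So the identity holds pointwise for almost every $a$. As $\mathcal R$ is countable, it holds for almost every $a$ simultaneously for all $R,T\in\mathcal R$ and all balanced triples. The operators are bounded and step functions are dense, so (4) follows. ∎

## 4. The Jacobi sums must agree

**Proposition 7.** *In the Setting of Section 3, $\theta(\alpha,\beta)=\theta(\alpha,\bar\beta)$.*

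*Proof.* Choose $a\in A$ for which properties 4 and 5 of Proposition 6 hold, and for which properties 2 and 3 hold at almost every point of the form $(a,y)$. Almost every $a\in A$ will do. Define
$$P=K_{\bar\alpha}K_\alpha,\qquad Q_\chi=D_\chi D_{\bar\chi},\qquad B=\{y:|k_\alpha(a,y)|=1\}.$$
Thus $Q_\chi$ is multiplication by $|k_\chi(a,\cdot)|^2$. Property 2 gives $A\subseteq B$ up to a null set, and property 4 gives $\nu(B)\le3$.

With $u_m$ as in property 4, we will prove
$$\theta(\alpha,\beta)\,\lim_{m\to\infty}\lim_{j\to\infty}\big\langle P^jQ_\beta K_{\bar\alpha}u_m,u_m\big\rangle=\int_B|k_\beta(a,y)|^2\,d\nu(y). \tag{7}$$

This suffices. The same proof gives (7) with $\beta$ replaced by $\bar\beta$. That replacement changes neither the double limit, since $Q_{\bar\beta}=Q_\beta$, nor the right side. The right side is at least $\nu(A)>0$. Hence the two values of $\theta$ are equal.

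To prove (7), put $\gamma=\overline{\alpha\beta}$ and $\theta=\theta(\alpha,\beta)$. Three instances of (4) are
$$\begin{aligned}
K_\alpha D_\beta K_\gamma&=\theta\,D_{\bar\gamma}K_{\bar\beta}D_{\bar\alpha},\\
K_{\bar\alpha}D_{\bar\gamma}K_{\bar\beta}&=\bar\theta\,D_\beta K_\gamma D_\alpha,\\
K_\gamma D_\alpha K_\beta&=\theta\,D_{\bar\beta}K_{\bar\alpha}D_{\bar\gamma}.
\end{aligned}\tag{8}$$
Since $|\theta|=1$, the first two give
$$P\,D_\beta K_\gamma=D_\beta K_\gamma\,Q_\alpha. \tag{9}$$
Iterate (9) and then use the third relation in (8). For every $j\ge0$,
$$D_\beta K_\gamma\,Q_\alpha^j\,D_\alpha K_\beta=P^jD_\beta K_\gamma D_\alpha K_\beta=\theta\,P^jQ_\beta K_{\bar\alpha}D_{\bar\gamma}. \tag{10}$$

The function $u_m$ is real and supported in $A$, so $D_\chi u_m=u_m$ for every $\chi\in\mathcal X$. Apply (10) to $u_m$ and take the inner product with $u_m$. By the symmetry of $k_\gamma$,
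$$\theta\,\big\langle P^jQ_\beta K_{\bar\alpha}u_m,u_m\big\rangle=\int|k_\alpha(a,y)|^{2j}\,k_\alpha(a,y)\,(K_\beta u_m)(y)\,(K_\gamma u_m)(y)\,d\nu(y).$$

The product $(K_\beta u_m)(K_\gamma u_m)$ is integrable. As $j\to\infty$, dominated convergence shows that the right side tends to
$$\int_Bk_\alpha(a,y)\,(K_\beta u_m)(y)\,(K_\gamma u_m)(y)\,d\nu(y).$$
This integrand is bounded by $1$, and $\nu(B)<\infty$. As $m\to\infty$, property 4 shows that the integral tends to
$$\int_Bk_\alpha(a,y)\,k_\beta(a,y)\,k_\gamma(a,y)\,d\nu(y).$$
By property 3, $k_\alpha(a,y)k_\gamma(a,y)=\overline{k_\beta(a,y)}$ for almost every $y\in B$. This proves (7). ∎

**Proof of Theorem 3.** Suppose the theorem fails for some $\varepsilon>0$. Taking $\eta=1/(n+4)$ and $q_0=n$ for $n\ge1$ gives a sequence of counterexamples as in the Setting, with $|\operatorname{Im}\theta(\alpha,\beta)|\ge\varepsilon$.

The Setting also holds for the pair $(\bar\beta,\alpha)$. Apply Proposition 7 to both pairs and use the symmetry of the Jacobi sum:
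$$\theta(\alpha,\beta)=\theta(\alpha,\bar\beta)=\theta(\bar\beta,\alpha)=\theta(\bar\beta,\bar\alpha)=\overline{\theta(\alpha,\beta)}.$$
So $\theta(\alpha,\beta)$ is real, a contradiction. ∎

## 5. Almost all primes

**Proof of Theorem 1.** By (1), $\omega(p,d)<\varepsilon\sqrt p$ whenever both $d$ and $p$ exceed $4/\varepsilon^2$. It therefore suffices to treat one fixed $d\ge4$.

Let $L=\mathbb Q(e^{2\pi i/d})$. For a prime ideal $\mathfrak p\nmid d$ of $L$, let $\chi_{\mathfrak p}$ be the $d$-th power residue symbol, a character of order $d$ of the residue field. Put
$$J_{\mathfrak p}=J(\chi_{\mathfrak p},\chi_{\mathfrak p}^2)\in\mathcal O_L,\qquad \psi(\mathfrak p)=J_{\mathfrak p}^2/N\mathfrak p.$$
We use two classical theorems.

* **Weil [We].** The function $\psi$ extends to a unitary Hecke character of $L$. Squaring removes the signs in Weil's normalization of Jacobi sums.
* **Hecke** (see [La, Chapter XV]). If a unitary Hecke character $\varphi$ is not of the form $\mathfrak a\mapsto(N\mathfrak a)^{it}$ with $t$ real, then $\sum_{N\mathfrak p\le x}\varphi(\mathfrak p)=o(x/\log x)$.

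No power $\psi^m$ with $m\ge1$ has the excluded form. Suppose one does, and take $\mathfrak p$ above a prime $p\equiv1\pmod d$. The ideals $\mathfrak p$ and $\bar{\mathfrak p}$ have the same norm $p$, while $\psi(\bar{\mathfrak p})=\overline{\psi(\mathfrak p)}$. So $\psi(\mathfrak p)^m$ is real, which gives $J_{\mathfrak p}^{4m}=p^{2m}$. Since $p$ is unramified in $L$, the $\mathfrak p$-adic valuation of $J_{\mathfrak p}$ would be $1/2$. This is impossible.

By the prime ideal theorem and Weyl's criterion, the values $\psi(\mathfrak p)$ are therefore equidistributed on the unit circle when the ideals are ordered by norm.

Fix $0<\delta<\varepsilon$. Let $p\equiv1\pmod d$ be a sufficiently large prime with $\omega(p,d)\ge\varepsilon\sqrt p$, and let $\mathfrak p$ lie above it. The pair $(\chi_{\mathfrak p},\chi_{\mathfrak p}^2)$ is admissible because $d\ge4$. Theorem 3, with $\delta$ in place of $\varepsilon$, gives
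$$|\psi(\mathfrak p)-1|=\frac{2|\operatorname{Im}J_{\mathfrak p}|}{\sqrt p}\le2\delta .$$
By equidistribution, the number of such primes $p\le x$ is at most $(O(\delta)+o(1))\,x/\log x$. Since $\delta$ is arbitrary, the theorem follows. ∎

## 6. Fixed characteristic

**Proof of Theorem 2.** Let $\chi$ be a character of order $d$ of $\mathbb F_q^\times$, and write $\tau(\cdot)$ for the Gauss sum. We use a theorem of Evans [Ev, Theorem 1]: if $\tau(\chi^j)/\sqrt q$ is a root of unity for all $1\le j\le d-1$, then $-1$ is a power of $p$ modulo $d$.

We claim that $J(\chi,\chi^j)/\sqrt q$ is not a root of unity for some $j$ with $2\le j\le d-2$. Suppose otherwise. Let $g_j$ be the class of $\tau(\chi^j)/\sqrt q$ in the unit circle modulo roots of unity. This quotient is a torsion-free group, which we write additively. The identities
$$J(\chi,\chi^j)=\frac{\tau(\chi)\tau(\chi^j)}{\tau(\chi^{j+1})},\qquad \tau(\chi^j)\tau(\chi^{d-j})=\pm q$$
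give $g_{j+1}=g_j+g_1$ for $2\le j\le d-2$, and $g_{d-j}=-g_j$ for $1\le j\le d-1$.

The case $j=d-2$ gives $g_2=2g_1$. Hence $g_j=jg_1$ for all $1\le j\le d-1$. Then $(d-1)g_1=-g_1$, so $g_1=0$ and all $g_j$ vanish. By Evans's theorem this contradicts the hypothesis on $p$, which proves the claim.

Fix such a $j$, and write $J(\chi,\chi^j)=\sqrt q\,e^{i\phi}$. Then $\phi/\pi$ is irrational. Composing $\chi$ and $\chi^j$ with the norm from $\mathbb F_{q^k}$ gives an admissible pair, trivial on $d$-th powers. By the Hasse–Davenport relation [LN, Theorem 5.26], its Jacobi sum is $(-1)^{k-1}q^{k/2}e^{ik\phi}$.

Fix $0<\delta<\varepsilon$. By Theorem 3, every sufficiently large $k$ with $\omega(q^k,d)\ge\varepsilon q^{k/2}$ satisfies $|\sin k\phi|\le\delta$. The multiples of $\phi$ are equidistributed modulo $\pi$, so these $k$ have upper density $O(\delta)$. Let $\delta\to0$. ∎

## References

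[BCC] N. Benedetto Proença, M. K. de Carli Silva, G. Coutinho, *Dual Hoffman bounds for the stability and chromatic numbers based on SDP*, arXiv preprint, 2019.

[BDR] I. Broere, D. Döman, J. N. Ridley, *The clique numbers and chromatic numbers of certain Paley graphs*, Quaestiones Math. 11 (1988).

[BEW] B. C. Berndt, R. J. Evans, K. S. Williams, *Gauss and Jacobi Sums*, Wiley, 1998.

[CYY] A. Cochrane, C. H. Yip, S. Yoo, *Additive decompositions of multiplicative subgroups via differential identities*, arXiv:2608.02568.

[DSW] D. Di Benedetto, J. Solymosi, E. P. White, *On the directions determined by a Cartesian product in an affine Galois plane*, Combinatorica 41 (2021).

[ES] G. Elek, B. Szegedy, *A measure-theoretic approach to the theory of dense hypergraphs*, Adv. Math. 231 (2012).

[Ev] R. J. Evans, *Pure Gauss sums over finite fields*, Mathematika 28 (1981).

[FK] A. Frieze, R. Kannan, *Quick approximation to matrices and applications*, Combinatorica 19 (1999).

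[HP] B. Hanson, G. Petridis, *Refined estimates concerning sumsets contained in the roots of unity*, Proc. London Math. Soc. 122 (2021); arXiv:1905.09134.

[Jo] V. F. R. Jones, *On knot invariants related to some statistical mechanical models*, Pacific J. Math. 137 (1989).

[Ka] A. Kalmynin, *On additive irreducibility of multiplicative subgroups*, preprint, 2025.

[La] S. Lang, *Algebraic Number Theory*, 2nd ed., Springer, 1994.

[LN] R. Lidl, H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.

[Lo] L. Lovász, *On the Shannon capacity of a graph*, IEEE Trans. Inform. Theory 25 (1979).

[No] K. Nomura, *An algebra associated with a spin model*, J. Algebraic Combin. 6 (1997).

[We] A. Weil, *Jacobi sums as "Grössencharaktere"*, Trans. Amer. Math. Soc. 73 (1952), 487–495.

[Y1] C. H. Yip, *Gauss sums and the maximum cliques in generalized Paley graphs of square order*, arXiv:2103.09438.

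[Y2] C. H. Yip, *Exact values and improved bounds on the clique number of cyclotomic graphs*, arXiv:2304.13213.
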